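\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{Exact Polarizability of the\\ Matrix Model Ground State}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

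\begin{abstract}
The static quadrupole polarizability of the zero-energy state of the
maximally supersymmetric $SU(N)$ matrix model is shown to equal
$N(N^2-1)/48$, for every $N$. At large $N$ this is the value, including
the numerical factor, required by the $R^4$ correction to
eleven-dimensional supergravity. An explicit upper bound for the size of
the state follows. The proof inverts the supercharge on weighted Hilbert
spaces and identifies the polarizability with an eigenvalue in
equivariant cohomology.
\end{abstract}

\section{Introduction}

The zero-energy state of the maximally supersymmetric $SU(N)$ matrix model
is meant to be the massless state of the supermembrane \cite{dWHN} and the
graviton of M-theory \cite{BFSS}. It is hard to study because it lies at
the bottom of a continuous spectrum \cite{dWLN}, and because the model has
no small parameter. Lundholm \cite{Lundholm} proposed weighted Hilbert
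spaces as a remedy for the first difficulty and tested them on a toy model.
After index computations \cite{Yi,SS,MNS} and mass deformation arguments
\cite{PR,KS}, a proof of existence and uniqueness for all $N$ has recently
been given in \cite{OAI}.

The question is now whether this state behaves as a graviton. Long-range
forces and three-point couplings agree with classical supergravity
\cite{BFSS,KT,HM}. The first term by which M-theory differs from
supergravity is the $R^4$ interaction. Green, Gutperle and Vanhove
\cite{GGV} fixed its coefficient by duality and left it as a challenge to
the matrix model to produce this number. Perturbative calculations did not
\cite{KK,HPSW}. There is numerical support at positive temperature
\cite{HHIN}, but we know of no analytic derivation from the model.

Here we compute exactly the response of the zero-energy state $\Psi$ to a
static tidal field. For $O_A=\sum A_{IJ}(X_I,X_J)$, with $A$ symmetric and
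traceless, we prove that
$$
\la O_A\Psi,H^{-1}O_A\Psi\ra=\frac{N(N^2-1)}{48}\,\tr A^2
\qquad\text{for all }N\ge2 .
$$
The left side involves the strongly coupled core of $\Psi$ and the whole
positive spectrum. The right side is, at large $N$, what the $R^4$
interaction predicts.

The closest earlier results concern $N=2$. Muramatsu \cite{Mur} showed that
the static response is finite and found its leading dependence on
frequency. The wave function has been computed numerically \cite{BL,MSY}.
Matos, Vilas Boas and Zhao \cite{MVZ} obtained a related protected
expectation value in the mass-deformed $SU(2)$ model by path integral
localization, and announced an extension to all $N$. Our proof uses none of
these results. It uses \cite{OAI} only to know that the state it produces
is the only one.

In Section 2 we define the model and state the weighted estimates that we
need. Section 3 contains the theorem, a bound for the size of $\Psi$, and
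the comparison with M-theory. The theorem is proved in Sections 4 and 5.
The weighted estimates are derived in Section 6 from an analysis of the
potential valleys.

\section{The model and the weighted spaces}

Let $\fg$ be a compact semisimple Lie algebra of dimension $n$, with adjoint
group $K$ and an invariant inner product $(\cdot,\cdot)$, extended
bilinearly to $\fg_\C$. Our case is $\fg=\mathfrak{su}(N)$ with
$(X,Y)=-\tr XY$; the others enter through an induction. Let
$\gamma^1,\dots,\gamma^9$ be real symmetric $16\times16$ Dirac matrices and
$\gamma^{IJ}=\frac12[\gamma^I,\gamma^J]$. The fermions
$\theta_1,\dots,\theta_{16}$ are $\fg$-valued. Their $16n$ components are
hermitian, anticommute, square to one, and act irreducibly on a space
$\cF_\fg$. We write $\theta(u)=u_\alpha\theta_\alpha$ for $u\in\C^{16}$ and
sum over repeated indices.

The Hilbert space $\cH$ consists of the $K$-invariant elements of
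$L^2(\fg^9;\cF_\fg)$, and all states below are $K$-invariant. The
supercharges
$$
Q(u)=-i\big(\theta(\gamma^Iu),\partial_I\big)
+\tfrac12\big(\theta(\gamma^{IJ}u),[X_I,X_J]\big)
$$
are $\Spin(9)$-covariant and satisfy $\{Q(u),Q(v)\}=2(u\cdot v)H$
\cite{dWHN}, where
$$
H=-\Delta+V+H_F,\quad V=\sum_{I<J}|[X_I,X_J]|^2,\quad
H_F=-\tfrac i2\gamma^I_{\alpha\beta}(X_I,[\theta_\alpha,\theta_\beta]),
$$
all brackets being those of $\fg$. Fix a real unit spinor $\eta$ with
$\gamma^8\eta=\eta$ and put $D=D_\fg=Q(\eta)$. This Dirac operator is
essentially self-adjoint on $C_0^\infty$, and $H=D^2$. Let $\cK=\cK_\fg$ be
its kernel and $P$ the projection onto $\cK$. For compactly supported $\psi$,
\begin{equation}\label{basic}
\|\nabla\psi\|^2+\|V^{\frac12}\psi\|^2\le\|D\psi\|^2+C\||X|^{\frac12}\psi\|^2,
\qquad \|Q(u)\psi\|\le C|u|\,\|D\psi\| .
\end{equation}
These bounds can be localized and weighted, since $|[D,w]|=|\nabla w|$ for
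real functions $w$. The constants $c,C>0$ may depend on $\fg$.

With $\la X\ra=(1+|X|^2)^{1/2}$, let $\cH_a$ be the space with norm
$\|\psi\|_a=\|\la X\ra^a\psi\|$, and let
$$
\cE_a=\{\psi\in\cH_a: D\psi\in\cH_{a+1}\}.
$$
By \eqref{basic}, every $Q(u)$ maps $\cE_a$ to $\cH_{a+1}$. In particular
$\Spin(9)$ acts on $\cE_a$.

\begin{prop}\label{weighted}
Let $a,a'\in(-\frac92,\frac72)$. If $\psi\in\cH_{a'}$ and
$D\psi\in\cH_{a+1}$, then
\begin{equation}\label{west}
\|\psi\|_a\le C\big(\|D\psi\|_{a+1}+\|\psi\|_{L^2(|X|<C)}\big).
\end{equation}
The space $\cK$ is finite-dimensional and contained in $\cH_a$. The map
$D:\cE_a\to\cH_{a+1}$ has kernel $\cK$ and range $\cK^\perp$. In particular,
\begin{equation}\label{hardy}
\|(1-P)\psi\|_{-1}\le C\|D\psi\|,\qquad \psi\in\cE_{-1}.
\end{equation}
\end{prop}

By the case $a=-1$ and Rellich's theorem, the form $\|D\psi\|^2$ has discrete
spectrum in $\cH_{-\alpha/2}$ for $\alpha>2$. This is the matrix model
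version of the discreteness theorem in \cite{Lundholm}.

We also need to describe states of energy $O(R^{-2})$ at distance $R$. The
centralizer of a nonzero commuting $9$-tuple is a subalgebra
$\fl=\fz\oplus\fl'$, with center $\fz\ne0$ and $\fl'$ semisimple or zero.
We choose one $\fl$ from each of the finitely many conjugacy classes. The
operator $D_\fz$ is a free Dirac operator on $\fz^9$.

\begin{prop}\label{profile}
Let $\mathcal A=\{r_1<|X|<r_2\}$ with $0\le r_1<r_2\le\infty$. A sequence
$\psi_R$, $R\to\infty$, which is bounded in $L^2(R\mathcal A)$ has, along a
subsequence, \emph{profiles}
$u_\fl\in L^2(\mathcal A\cap\fz^9;\cF_\fz\otimes\cK_{\fl'})$ with the
following properties.

(a) They depend linearly and $\Spin(9)$-equivariantly on the sequence, and
vanish if $\psi_R\to0$. Multiplication by $w(X/R)$ or by
$(\theta(u),v(X/R))$, with $w$ invariant, $v$ equivariant and both
continuous, becomes multiplication by the restriction to $\fz^9$.

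(b) If $RD\psi_R$ is also bounded, its profiles are $D_\fz u_\fl$. Moreover,
for continuous invariant $w$ with compact support in $\mathcal A$,
$$
\int w(X/R)|\psi_R|^2\,dX\ \to\ \sum_\fl\int_{\fz^9}w\,|u_\fl|^2\,dz .
$$
\end{prop}

Both propositions are proved in Section 6.

\section{Polarizability of the zero-energy state}

Let $\Psi\in\cK$ be a unit vector. It is $\Spin(9)$-invariant
\cite{SS2,HH2}; a short proof is included in Section 4.1. For a traceless
symmetric $9\times9$ matrix $A$, put $O_A=A_{IJ}(X_I,X_J)$. By Schur's lemma
the spectral measure of $H$ in the vector $O_A\Psi$ is $\tr(A^*A)\,\nu$,
with $\nu$ independent of $A$ and $\nu(\{0\})=0$. The \emph{polarizability}
of $\Psi$ is
$$
\chi=\int_0^\infty E^{-1}\,d\nu(E).
$$

\begin{thm}\label{main}
For $\fg=\mathfrak{su}(N)$ and every $N\ge2$ there is a normalized
zero-energy state with
$$
\chi=\frac{N(N^2-1)}{48}.
$$
\end{thm}

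\noindent
By \cite{OAI}, $\dim\cK=1$, so this is the polarizability of the ground state.

The proof uses a nilpotent supercharge $Q$ and a deformation $Q+\eps S$ of it
by a rotation. One quadrupole operator, $T$, commutes with both. We first
show that the matrix element of $T$ between the deformations of $\Psi$ is
$4\chi\eps^2$. We then add a mass term. The irreducible representation of
$\mathfrak{su}(2)$ becomes a critical point of a Morse function, and gives a
cohomology class on which $T$ equals $\eps^2N(N^2-1)/12$. Finally we show
that this class converges to a zero-energy state as the mass is removed,
fast enough for the two numbers to agree.

Before the proof we give two consequences.

\subsection{The size of the state}

\begin{cor}
The state of Theorem \ref{main} satisfies
$\la\Psi,|X|^2\Psi\ra\le3N(N^2-1)$.
\end{cor}

\begin{proof}
Let $k,t,v,f$ be the expectations of $|X|^2,-\Delta,V,H_F$. They are finite
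by \eqref{basic} and Proposition \ref{weighted}, and
$|X|\nabla\Psi\in L^2$ for the same reason. For diagonal $A$, invariance shows
that the normalized state $\Psi(e^{sA}X)$ has energy
$$
\frac t9\sum_Ie^{2sA_{II}}+\frac v{36}\sum_{I<J}e^{-2s(A_{II}+A_{JJ})}
+\frac f9\sum_Ie^{-sA_{II}} .
$$
This is nonnegative and vanishes at $s=0$. Taking $A=1$ gives $t=v=-f/2$. For
traceless $A$ the coefficient of $s^2$ gives
$\|D(AX\cdot\nabla\Psi)\|^2=\frac v2\tr A^2$. Since
$HO_A\Psi=-4AX\cdot\nabla\Psi$ and $|DO_A\Psi|=2|AX||\Psi|$, we find
$$
\int E\,d\nu=\frac{4k}9,\qquad\int E^3\,d\nu=8v .
$$
Also $|H_F(X)|=\frac12\tr|\gamma^I\otimes\ad X_I|\le8\sqrt{2Nn}\,|X|$, so
$v\le4\sqrt{2Nnk}$. The Cauchy--Schwarz inequality $(4k/9)^2\le8v\chi$ now
gives $k\le\frac94\,2^{1/3}Nn$.
\end{proof}

The known lower bound has order $N^{5/3}$ \cite{Pol,Lin}, which is expected to
be the true order. We have not closed this gap.

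\subsection{Comparison with the $R^4$ interaction}

This subsection is a physical comparison at the level of effective field
theory, and nothing below depends on it.

For unit longitudinal radius the physical Hamiltonian is
$\frac12(-\Delta+g^2V+gH_F)$, with $p^+=N$. The coupling $g$ is $2\pi$ times
the membrane tension, so $g=\ell^{-3}$ if $16\pi G=(2\pi)^5\ell^9$. A plane
gravitational wave with curvature
$\mathcal R_{IJ}:=R_{\mu I\nu J}p^\mu p^\nu=N^2A_{IJ}$ adds $\frac12O_A$ to
the Hamiltonian \cite{KT}. By scaling, the second-order energy shift is
$-\frac12g^{-2}\chi\tr A^2$. Multiplying by $2p^+$, Theorem \ref{main} gives
the mass shift
\begin{equation}\label{shift}
\delta M^2=-\Big(1-\frac1{N^2}\Big)\frac{\ell^6}{48}\tr\mathcal R^2 .
\end{equation}

In M-theory the $R^4$ interaction multiplies the four-graviton tree amplitude
by $1+\ell^6stu/384$ \cite{GGV,CPY}. It therefore contributes
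$a=8\pi G\ell^6s^4/384$ to the forward amplitude. A wave of frequency
$\omega$ with $n_0$ gravitons per unit volume shifts $M^2$ by
$-n_0a/2\omega$. The mean value of $\tr\mathcal R^2$ in this wave is
$8\pi Gn_0s^4/16\omega$. Hence $\delta M^2=-\frac1{48}\ell^6\tr\mathcal R^2$,
which is \eqref{shift} at $N=\infty$. The power $N^3$ in Theorem \ref{main}
is thus the one demanded by eleven-dimensional boost invariance, and its
coefficient is the number asked for in \cite{GGV}.

\section{The polarizability as a cohomological pairing}

\subsection{De Rham form of the supercharge}

We use the cohomological form of the model (cp.\ \cite{Witten,MNS,HLT}).
Let $j,k,l$ run from $1$ to $7$, and put
$$
\phi=X_8+iX_9,\qquad s=\tfrac12(\eta+i\gamma^9\eta),\qquad Q=Q(s).
$$
Then $Q^2=0$, $D=Q+Q^*$ and $H=\{Q,Q^*\}$. The spinors $s,\gamma^js$ and
their conjugates form a basis of $\C^{16}$. The only nonzero products among
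them are $s\cdot\bar s=\frac12$ and
$\gamma^js\cdot\gamma^k\bar s=\frac12\delta_{jk}$. Moreover
\begin{equation}\label{spinor}
\gamma^8s=\bar s,\qquad\gamma^9s=i\bar s,\qquad
\gamma^{jk}s=-ic_{jkl}\gamma^ls,
\end{equation}
where $c_{jkl}$, defined by $\gamma^{jk}\eta=c_{jkl}\gamma^l\gamma^9\eta$, is
the $G_2$ three-form of $\eta$. The operators $e^j=-i\theta(\gamma^js)$,
$e^0=-i\theta(\bar s)$ and their adjoints $\iota_j,\iota_0$ are canonical
creation and annihilation operators, and \eqref{spinor} gives
\begin{equation}\label{deRham}
Q=(e^j,\partial_j+\partial_jW)+2(e^0,\partial_{\bar\phi})
+i(\iota_j,[\phi,X_j])+\tfrac i2(\iota_0,[\phi,\bar\phi]),
\end{equation}
with $W=\frac16c_{jkl}(X_j,[X_k,X_l])$. We regard states as differential
forms, with $e^j=dX_j\wedge$ and $2e^0=d\bar\phi\wedge$. In suitable
orthonormal coordinates on $\R^7$,
$$
W=\re(Z_1,[Z_2,Z_3])+(X_7,\mu),\qquad Z_a=X_{2a-1}+iX_{2a},\quad
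\mu=\sum_{a=1}^3[X_{2a-1},X_{2a}].
$$

The \emph{charge}
$$
(\text{degree in }dX)-(\text{degree in }d\bar\phi)
+2(\phi,\partial_\phi)-2(\bar\phi,\partial_{\bar\phi})-3n
$$
is a multiple of the generator of rotations in the $(8,9)$-plane. Let
$\kappa\in\mathrm{Lie}\,G_2$ be the rotation
$(Z_1,Z_2,Z_3,X_7)\mapsto(-Z_2,Z_1,0,0)$, so that
$|\kappa|^2=\sum\kappa_{jk}^2=4$. Put
$$
S=i\kappa_{jk}(\iota_j,X_k),\qquad T=(\phi,\phi).
$$
The operators $Q,S,T$ change the charge by $1,-1,4$. The function $T$
commutes with $Q$ and $S$, and $T=O_A$ with $\tr A^*A=4$. We have $S^2=0$,
and by Cartan's formula $\{Q,S\}=iL_\kappa$. Here $L_\kappa$ is the Lie
derivative, which generates the action of $\kappa\in\mathfrak{so}(9)$ on
states. Hence $(Q+\eps S)^2=0$ on $\kappa$-invariant states.

Since $Q$ and $Q^*$ annihilate $\cK\subset\cH_1$, the matrix elements of
$L_\kappa$ in $\cK$ vanish. As $\mathfrak{so}(9)$ is simple, $\Spin(9)$ acts
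trivially on $\cK$, for every $\fg$.

For an antisymmetric matrix $\Gamma$ let
$\sigma(\Gamma)=\frac14\Gamma_{\alpha\beta}(\theta_\alpha,\theta_\beta)$. Put
$\gamma^-=\gamma^8-i\gamma^9$, and for $\lambda\in\mathfrak{so}(7)$ put
$\hat\lambda=\frac14\lambda_{jk}\gamma^{jk}$ and
$$
M_\lambda=\lambda_{jk}(\bar\phi,[X_j,X_k])+i\sigma(\hat\lambda\gamma^-).
$$
These operators are components of a $\Spin(9)$ three-form.

\begin{lem}\label{algebra}
Let $h=(X_1,\bar\phi)$, $S_h=[Q,h]$ and $\lambda^0_{jk}=\frac12c_{1jk}$. Then
$$
\{Q^*,S\}=M_\kappa,\qquad
\{Q^*,S_h\}=M_{\lambda^0}+\tfrac34[H,h]+\tfrac12J,
$$
where $J=(\bar\phi,\partial_1)-2(X_1,\partial_\phi)+\frac12\sigma(\gamma^-\gamma^1)$
is a generator of $\mathfrak{so}(9)_\C$.
\end{lem}

\begin{proof}
We have $[Q^*,h]=-(\iota_1,\bar\phi)$ and
$[H,h]=-2(\bar\phi,\partial_1)-4(X_1,\partial_\phi)$. From \eqref{deRham},
\begin{align}
\{Q^*,S\}&=\kappa_{jk}(\bar\phi,[X_j,X_k])+i\kappa_{jk}(\iota_j,\iota_k),\nonumber\\
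\{Q^*,S_h\}&=[H,h]+\{Q,(\iota_1,\bar\phi)\}
=[H,h]+(\bar\phi,\partial_1+\partial_1W)+2(e^0,\iota_1).\label{Mh}
\end{align}
The bosonic terms are as claimed. It remains to check that
$$
i\kappa_{jk}(\iota_j,\iota_k)=\sigma(i\hat\kappa\gamma^-),\qquad
2(e^0,\iota_1)-\tfrac14\sigma(\gamma^-\gamma^1)=\sigma(i\hat\lambda^0\gamma^-).
$$
Write the left sides as $\sigma(\Gamma)$, using
$(\theta(u),\theta(v))=2\sigma(uv^T-vu^T)$ for $u\cdot v=0$. All four matrices
annihilate $\bar s$ and $\gamma^l\bar s$. On the other basis vectors use
\eqref{spinor} together with $\gamma^-s=2\bar s$,
$[\hat\lambda,\gamma^l]=\lambda_{jl}\gamma^j$, $\hat\kappa\bar s=0$ and
$\hat\lambda^0\bar s=\frac{3i}4\gamma^1\bar s$. In the first identity both
matrices send $s\mapsto0$ and $\gamma^ls\mapsto-2i\kappa_{jl}\gamma^j\bar s$.
In the second both send
$$
s\mapsto-\tfrac32\gamma^1\bar s,\qquad\gamma^1s\mapsto\tfrac32\bar s,\qquad
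\gamma^ls\mapsto\tfrac i2c_{1jl}\gamma^j\bar s\quad(l\ne1).
$$
This proves the lemma.
\end{proof}

\subsection{The second-order coefficient}

Fix $b\in(3,\frac72)$. From now on $\eps$ is a real formal variable with
$\eps^3=0$, and we write $\psi(\eps)=\psi_0+\eps\psi_1+\eps^2\psi_2$.

\begin{prop}\label{pairing}
For $\Psi\in\cK$ there are smooth $\kappa$-invariant
$\Psi_k,\Psi'_k\in\cE_{b-2k}$ of charges $-2k$ and $2k$, linear in $\Psi$,
with $\Psi_0=\Psi_0'=\Psi$ and
$$
(Q+\eps S)\Psi(\eps)=0,\qquad(Q^*+\eps S^*)\Psi'(\eps)=0 .
$$
Also $T\Psi=Q\zeta$ for a smooth $\kappa$-invariant $\zeta\in\cE_{b-3}$ of
charge $3$. If $\|\Psi\|=1$, then $\chi<\infty$ and
$$
\la\Psi'(\eps),T\Psi(\eps)\ra=4\chi\,\eps^2 .
$$
\end{prop}

\begin{proof}
We first invert $H$. Let $-\frac92<a<\frac72$. If $\psi\in\cE_a$ and
$H\psi=0$, then $D\psi\in\cK\cap\cK^\perp$ by Proposition \ref{weighted}, so
$\psi\in\cK$. Now let $a<\frac52$ and let $f\in\cH_{a+2}$ have nonzero charge.
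Then $f\perp\cK$. Applying Proposition \ref{weighted} twice and projecting
onto the charge of $f$, we get a unique $H^{-1}f\in\cE_a$ of that charge. The
identity $DQ(u)=2(\eta\cdot u)H-Q(u)D$ shows that $Q(u)H^{-1}f\in\cE_{a+1}$.
If $Qf=0$, then $QH^{-1}f\in\cK\cap\cK^\perp$, and so
\begin{equation}\label{exact}
f=Q\,(Q^*H^{-1}f).
\end{equation}
The same holds with $Q$ and $Q^*$ exchanged. We may therefore take
$$
\Psi_k=-Q^*H^{-1}S\Psi_{k-1},\qquad\Psi'_k=-QH^{-1}S^*\Psi'_{k-1},\qquad
\zeta=Q^*H^{-1}T\Psi .
$$
Since $DH^{-1}T\Psi\in\cH$, the polarizability is finite, and
$$
\la T\Psi,H^{-1}T\Psi\ra=\la\bar T\Psi,H^{-1}\bar T\Psi\ra=4\chi .
$$
The pairings $\la\Psi'_j,T\Psi_k\ra$ with $j+k\le2$ converge because $b>3$.
They vanish by charge unless $j+k=2$.

Let $M$ and $U$ be operators which lower the charge by $2$ and $4$. Consider
$\psi(\eps)$ and $\psi'(\eps)$ which start with $\Psi$, have coefficients in
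$\cE_{b-2k}$ of charges $-2k$ and $2k$, and are annihilated by
$H+\eps M+\eps^2U$ and by its formal adjoint, respectively. Such a pair is
unique if it exists. We then define $B(M,U)$ by
$\la\psi'(\eps),T\psi(\eps)\ra=B(M,U)\eps^2$. Since $Q^*\Psi_k=Q\Psi_k'=0$ and
$H+\eps M_\kappa=\{Q^*,Q+\eps S\}$, the number that we want is
$B(M_\kappa,0)$.

Each $\lambda\in\mathfrak{so}(7)$ is a linear combination of
$\Spin(7)$-conjugates of $\kappa$. Thus $M_\lambda$ is a sum of
anticommutators of supercharges with matrices linear in $X$. The mapping
properties of $H^{-1}$ then show that the pair exists for $(M_\lambda,0)$.
Now $B(M_\lambda,0)$ is an invariant quadratic form on $\mathfrak{so}(7)$,
hence a multiple of $|\lambda|^2$. We evaluate it at $\lambda^0$, where
$|\lambda^0|^2=\frac32$.

Let $M_h=\{Q^*,S_h\}$, and construct $\psi,\psi'$ as above with $S_h$ in place
of $S$. Since $Q+\eps S_h=e^{-\eps h}Qe^{\eps h}$, the coefficients of
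$e^{\eps h}\psi$ are $Q$-closed and those of $e^{-\eps\bar h}\psi'$ are
$Q^*$-closed. By \eqref{exact}, the coefficients with $k\ge1$ have primitives
in $\cE_{b-2k-1}$. Integration by parts, which is allowed since $2b>6$, gives
$B(M_h,0)=0$.

Conjugating the operator by $e^{3\eps h/4}$ does not change $B$. By
\eqref{Mh}, $[[H,h],h]=-2\bar T$ and $[M_h,h]=-\bar T$. Lemma \ref{algebra}
therefore gives
$$
e^{3\eps h/4}(H+\eps M_h)e^{-3\eps h/4}
=H+\eps\big(M_{\lambda^0}+\tfrac12J\big)+\tfrac3{16}\eps^2\bar T .
$$
Compare the pair for this operator with the pair for $(M_{\lambda^0},0)$. As
$J\Psi=0$, the coefficient $\psi_1$ is the same. The coefficient $\psi_2$
changes by $-H^{-1}(\frac12J\psi_1+\frac3{16}\bar T\Psi)$. The $J$-term
belongs to the three-form representation of $\Spin(9)$, so it is orthogonal
to $\bar T\Psi$. The same applies to $\psi'$. Hence
$$
0=B(M_{\lambda^0},0)-2\cdot\tfrac3{16}\cdot4\chi .
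$$
It follows that $B(M_\lambda,0)=|\lambda|^2\chi$, and in particular
$B(M_\kappa,0)=4\chi$.
\end{proof}

As a check, the supercharge used in \cite{MVZ} corresponds formally to a
rotation with angles $(2,-1,-1)/6$, for which $|\lambda|^2=\frac13$. For
$N=2$, Theorem \ref{main} then gives $|\lambda|^2\chi=\frac1{24}$. This is the
strong-coupling coefficient in their equation (11).

\section{The massive model}

In this section $\fg=\mathfrak{su}(N)$, and states are $\kappa$-invariant and
of definite charge. Only finitely many charges occur. Following the idea of
\cite{PR,KS} we add a mass term:
$$
q=\sum_{a=1}^3(X_{2a-1},X_{2a})+\tfrac12|X_7|^2+\tfrac12|\phi|^2,\qquad
Q_m=e^{-mq}Qe^{mq},\qquad D_m=Q_m+Q_m^* .
$$
The function $q$ is $\kappa$-invariant and has charge zero, and
$|\nabla q|=|X|$. We take $m>0$ small and put
$$
R=m^{-1/2},\qquad\|\psi\|_*=\|\psi\|+R\|D\psi\|+R^{-1}\||X|\psi\| .
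$$

\subsection{Confinement and the spectral gap}

\begin{lem}\label{confine}
In each charge, $\|\psi\|_*\le C(\|\psi\|+R\|D_m\psi\|)$, uniformly for small
$m$. On the subspace $\phi=0$, the function $f=W+mq$ satisfies
$|\nabla f|\ge\frac12m|X|$ for large $|X|$.
\end{lem}

\begin{proof}
There is an equivariant Lipschitz field $v=(v_1,\dots,v_7)$ on $\fg^9$ with
\begin{equation}\label{cubic}
|v|\le\tfrac18|X|,\qquad|\nabla q\cdot\nabla W-v\cdot\nabla W|\le CV/|X| .
\end{equation}
By homogeneity and a partition of unity, it suffices to construct $v$ near
each orbit on the unit sphere. Where $V\neq0$ take $v=0$. Near a commuting
tuple use the coordinates $X=z+w+y$ of Section 6.1, and take
$v_j=(\partial_jq)(w+y)$. The remainder is a combination of terms
$(z_j,[X_k,X_l])=(z_j,[y_k,y_l])$, which are $O(V)$ by \eqref{Vlower}.

From \eqref{deRham},
$$
D_m^2=H+m^2|X|^2+2m\nabla q\cdot\nabla W
+2m\big((\bar\phi,\partial_{\bar\phi})-(\phi,\partial_\phi)\big)+O(m),
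$$
and the fourth term is $O(m)$ at fixed charge. We also have
$$
\re\la\psi,\{Q,(\iota_j,v_j)\}\psi\ra=\la\psi,v\cdot\nabla W\psi\ra+O(\|\psi\|^2),
$$
where the left side is at most $\frac14\|D\psi\|\,\||X|\psi\|$ in modulus.
Finally, \eqref{basic} applied to $\la X\ra^{-1/2}\psi$ bounds the expectation
of $V/|X|$ by $C(\|D\psi\|^2+\|\psi\|^2)$. For small $m$ these facts give
$$
\|D_m\psi\|^2\ge\tfrac12\big(\|D\psi\|^2+m^2\||X|\psi\|^2\big)-Cm\|\psi\|^2,
$$
which is the first claim. The second follows from \eqref{cubic}, because
$|\nabla W|^2=V$ at $\phi=0$.
\end{proof}

Thus $D_m^2$ has compact resolvent in each charge. Let $\Pi$ be the projection
onto its kernel, the \emph{harmonic} states. We combine Lemma \ref{confine}
with the identity
$$
\|D_m(w\psi)\|^2=\re\la w^2\psi,D_m^2\psi\ra+\||\nabla w|\psi\|^2,
$$
taking for $w$ bounded truncations of $\la X\ra^k$. Induction on $k$ and
interior elliptic estimates show that $\Pi$ and the Green operator preserve
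the Schwartz class. So the Hodge decomposition holds for Schwartz states, and
\emph{exact} will refer to this class. Taking $w=|X|$ gives
\begin{equation}\label{fourth}
\||X|^2\Pi\|\le CR^2 .
\end{equation}

\begin{lem}\label{gap}
(a) For small $m$ there are no harmonic states of a given odd or negative
charge, and the nonzero spectrum of $D_m^2$ in a given charge is at least $cm$.

(b) Let $\rho_m$ be harmonic unit vectors of charge zero, and suppose that
$m\|\Pi T\rho_m\|\to0$ as $m\to0$. Then $\|P\rho_m\|\to1$.
\end{lem}

\begin{proof}
Let $\psi_m$ have fixed charge, with $\|\psi_m\|+R\|D_m\psi_m\|$ bounded. By
Lemma \ref{confine}, Proposition \ref{profile} applies on $\fg^9\setminus0$,
and no mass escapes to $|X|\gg R$. By \eqref{hardy}, $(1-P)\psi_m$ has norm
$O(\delta)$ on $|X|<\delta R$. Hence, along a subsequence,
\begin{equation}\label{mass}
\lim\|\psi_m\|^2=\lim\|P\psi_m\|^2+\sum_\fl\|u_\fl\|^2 .
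\end{equation}
The profiles of $RD_m\psi_m$ are $D_\infty u_\fl$, where $D_\infty$ is the
operator $D_m$ with $m=1$ for the abelian algebra $\fz$. This equation extends
across the origin, as at the end of Section 6.2. The profiles have the same
charge as $\psi_m$, and $\cK_{\fl'}$ carries no charge.

The $L^2$ kernel of $D_\infty$ is explicit. In the variables $X_1,\dots,X_7$
we have the Witten Laplacian of a quadratic form of index $3\dim\fz$. Its
kernel is spanned by one Gaussian form $G$ of that degree. In $\phi$ we have
the Dolbeault operator with Gaussian weight. So the kernel consists of the
states $p(\phi)e^{-|\phi|^2/2}G$ with $p$ holomorphic, and the charge is
$2\deg p$.

If the charge is odd or negative and $RD_m\psi_m\to0$, all terms on the right
of \eqref{mass} vanish. This proves (a) for such charges. An eigenvector of
even charge with nonzero eigenvalue is mapped by $Q_m$ or $Q_m^*$ to one of
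odd charge, which proves the rest of (a).

In (b), $mT\rho_m$ is closed, and it is bounded by \eqref{fourth}. By (a),
$mT\rho_m=RD_m\zeta_m+o(1)$ with $\zeta_m$ bounded and of charge $3$. The
profiles $u_\fl$ of $\rho_m$ therefore satisfy $D_\infty u_\fl=0$, and
$Tu_\fl$ is in the range of $D_\infty$. But $Tu_\fl$ is also in the kernel, by
the description above. Hence $u_\fl=0$, and \eqref{mass} gives the claim.
\end{proof}

\subsection{The class of the fuzzy sphere}

Let $E_1,E_2,E_3\in\mathfrak{su}(N)$ act irreducibly and satisfy
$[E_1,E_2]=E_3$ and its cyclic permutations. Then
$$
c_N:=(E_3,E_3)=N(N^2-1)/12 .
$$

\begin{prop}\label{sphere}
For every $m>0$ there are Schwartz states $\Xi_k$ of charge $-2k$ such that
$\Xi(\eps)$ is closed and $(T-c_N\eps^2)\Xi(\eps)$ is exact for $Q_m+\eps S$,
while $\Xi_0$ is not $Q_m$-exact.
\end{prop}

\begin{proof}
Consider invariant forms on $\fg^7$ which depend polynomially on $\phi$. On
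them, $e^{W+mq}(Q_m+\eps S)e^{-W-mq}$ is the equivariant differential
$d_\eps=d+i\iota$, where $\iota$ is contraction with the vector field
$[\phi,X]+\eps\kappa X$. We apply Morse theory to the function $f$ of Lemma
\ref{confine}:
$$
f=\re F+(X_7,\mu)+\tfrac m2|X_7|^2,\qquad
F=(Z_1,[Z_2,Z_3])-\tfrac{im}2\sum_a(Z_a,Z_a).
$$

\emph{Critical points.}
We have $\nabla_Zf=\overline{\partial F}+i[X_7,Z]$. Since $F$ is
$K_\C$-invariant, $dF$ vanishes on the second term. So the two terms are
orthogonal, and $\im F$ is constant along the gradient flow. At a critical
point both terms vanish and $\mu+mX_7=0$. Pairing the last equation with $X_7$
gives $X_7=0$, and then $\mu=0$.

The equation $\partial F=0$ says that $Z/im$ is a representation of
$\mathfrak{su}(2)_\C$. If its irreducible parts have dimensions $n_i$, then
$F=\frac{im^3}{24}\sum n_i(n_i^2-1)$. This sum is strictly largest for the
irreducible representation. The zeros of $\mu$ in a $K_\C$-orbit form a single
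$K$-orbit \cite{KN}. Let $X_*$ be the point $Z=imE$, $X_7=0$. For small
$\delta_0$, the only critical points in the flow-invariant set
$$
\mathcal U=\{|\im F-\im F(X_*)|\le\delta_0\}
$$
are thus those of the orbit $KX_*$. This orbit is free, and $f=0$ on it.

At $X_*$, split the tangent space as
$[\fg,Z]\oplus i[\fg,Z]\oplus\mathcal V\oplus\fg$. Here $\mathcal V$ is the
orthogonal complement of the $K_\C$-orbit in $\fg_\C^3$, and the last summand
is the $X_7$-direction. By Whitehead's lemma the Hessian of $F$ has kernel
$[\fg_\C,Z]$, so its real part has signature $(2n,2n)$ on $\mathcal V$. The map
$d\mu$ vanishes on $[\fg,Z]\oplus\mathcal V$ and is invertible on $i[\fg,Z]$.
So the Hessian of $f$ has signature $(n,n)$ on $i[\fg,Z]\oplus\fg$.

The circle generated by $\kappa+\ad E_3$ fixes $X_*$. By the equivariant Morse
lemma \cite{Was}, a neighbourhood of the orbit has coordinates
$(k,p_+,p_-)\in K\times\R^{3n}\times\R^{3n}$ in which
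$f=|p_+|^2-|p_-|^2$. The group $K$ acts on $k$ from the left. The rotation
$e^{t\kappa}$ acts by $k\mapsto ke^{-tE_3}$ and by rotations of $p_\pm$.

\emph{Local forms.}
Fix a small $\delta>0$. Let $\tau(\eps)$ be a $d_\eps$-closed invariant form in
the variable $p_-$, supported in $|p_-|^2\le\delta/4$, with $\tau_k$ of degree
$3n-2k$ and $\int\tau_0=1$. It exists because the compactly supported
cohomology of a ball vanishes below top degree. Put $\omega=k^{-1}dk$ and
$\phi'=k^{-1}\phi k$, so that $\iota\omega=\phi'-\eps E_3$. The Maurer--Cartan
equation gives
$d(\phi'+\eps E_3,\omega)=\frac12(\phi'-\eps E_3,[\omega,\omega])$. Therefore
$$
\beta=-i(\phi'+\eps E_3,\omega)+\tfrac16(\omega,[\omega,\omega])
\quad\text{satisfies}\quad d_\eps\beta=T-c_N\eps^2 .
$$
Let also $\tau'=\tau_0(p_+)\wedge\mathrm{vol}_K$. On the slab $|f|<\delta$, the
supports of $\tau$ and $\tau'$ stay in a compact part of the chart, in the
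interior of $\mathcal U$. We extend both forms by zero to the whole slab.

\emph{Extension.}
Choose a smooth increasing function $\ell:\R\to(-\delta,\delta)$ equal to the
identity on $[-\frac\delta2,\frac\delta2]$. For $X\in\mathcal U$, let
$\varrho(X)$ be the point at level $\ell(f(X))$ on the trajectory of
$Y=\nabla f/\la X\ra$ through $X$. By Lemma \ref{confine},
$$
Yf\ge c\la X\ra\ge c'(1+|f|)^{1/3}\quad\text{on }\mathcal U\cap\{|f|\ge\delta/2\}.
$$
So $\varrho$ is well defined, smooth and equivariant, and the travel time is at
most $C(1+|f(X)|)^{2/3}$. All derivatives of $Y$ of positive order are bounded.
Use Gronwall's inequality and the implicit function theorem. They show that,
where $\varrho(X)$ lies in a compact set, $|X|$ and each derivative of
$\varrho$ are bounded by $\exp(C(1+|f(X)|)^{2/3})$.

On the support of $\varrho^*\tau$ we have $f\ge-\delta/4$, and on that of
$\varrho^*\tau'$ we have $f\le\delta/4$. Extend these forms by zero outside
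$\mathcal U$. Then
$$
\Xi=e^{-W-mq}\varrho^*\tau,\qquad
\Upsilon=e^{-W-mq}\varrho^*(\beta\wedge\tau)
$$
are Schwartz states, and $e^f\varrho^*\tau'$ is a Schwartz form on $\fg^7$. By
construction $\Xi$ is closed, and $(Q_m+\eps S)\Upsilon=(T-c_N\eps^2)\Xi$.

Suppose that $\Xi_0$ were exact. Setting $\phi=0$ and $d\bar\phi=0$, we would
get $\varrho^*\tau_0=d(e^f\zeta)$ for a Schwartz form $\zeta$. By Stokes'
theorem, $\int\varrho^*\tau_0\wedge\varrho^*\tau'=0$. But the integrand is
supported in $|f|\le\delta/4$, where $\varrho$ is the identity. So the integral
is $\pm\mathrm{vol}(K)\neq0$.
\end{proof}

\subsection{Removing the mass}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{confine} and \ref{gap}(a), a $Q_m$-closed Schwartz state $g$ of
odd or negative charge has a primitive $r$ with
\begin{equation}\label{primitive}
\|r\|_*\le CR\|g\| .
\end{equation}
The same holds for $Q_m^*$.

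Let $\vartheta$ be a smooth radial cutoff, equal to $1$ for $|X|\le R$ and to
$0$ for $|X|\ge2R$. For $\Psi$ in a bounded subset of $\cK$, put
$$
a(\eps)=\vartheta e^{-mq}\Psi(\eps),\qquad a'(\eps)=\vartheta e^{mq}\Psi'(\eps).
$$
The exponentials are uniformly bounded on the support of $\vartheta$. Only
$\nabla\vartheta$ contributes to $(Q_m+\eps S)a$ and to $(Q_m^*+\eps S^*)a'$.
Their $k$th coefficients are therefore $O(R^{2k-b-1})$.

By \eqref{primitive} there is $r_0$ such that $a_0+r_0$ is closed and
$\|r_0\|_*=O(R^{-b})$. Define the linear map $I_m\Psi=\Pi(a_0+r_0)$. Since
$\|D_ma_0\|=O(m)$, the spectral gap shows that $I_m\Psi\to\Psi$. With $\zeta$
from Proposition \ref{pairing},
$$
Ta_0=Q_m(\vartheta e^{-mq}\zeta)+O(R^{2-b}).
$$
Using \eqref{fourth} for the term $Tr_0$, and the fact that $T$ preserves exact
states, we obtain
\begin{equation}\label{small}
\|\Pi TI_m\Psi\|=O(R^{2-b}).
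\end{equation}

Normalize the class of Proposition \ref{sphere} by $\|\Pi\Xi_0\|=1$, and write
$$
\Pi\Xi_0=I_m\Psi^m+\rho,\qquad\Psi^m\in\cK,\quad\rho\perp I_m\cK .
$$
Lemma \ref{gap}(b) implies $\|\Pi T\rho\|\ge cR^2\|\rho\|$ for all harmonic
$\rho\perp I_m\cK$ of charge zero. Since $T\Xi_0$ is exact, \eqref{small} gives
$\|\rho\|_*=O(R^{-b})$. In particular $\|\Psi^m\|\to1$. Along a subsequence,
$\Psi^m$ converges to a unit vector $\Psi\in\cK$.

Now build $a$ and $a'$ from $\Psi^m$, and replace $r_0$ by $r_0+\rho$. Then
$a_0+r_0$ is cohomologous to $\Xi_0$. We use \eqref{primitive} order by order,
together with $\|Sr\|+\|S^*r\|\le CR\|r\|_*$. At each step the right-hand side
is closed and has odd charge. We obtain $\Phi=a+r$ and $\Phi'=a'+r'$ with
$$
(Q_m+\eps S)\Phi=0,\quad(Q_m^*+\eps S^*)\Phi'=0,\quad
\|r_k\|_*+\|r'_k\|_*=O(R^{2k-b}).
$$
The difference $\Phi-\Xi$ is $(Q_m+\eps S)$-exact. Indeed, its constant term is
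$Q_m$-exact, and the higher obstructions have negative charge. Proposition
\ref{sphere} now gives $\la\Phi',(T-c_N\eps^2)\Phi\ra=0$, that is,
\begin{equation}\label{final}
\sum_{j+k=2}\la\Phi'_j,T\Phi_k\ra=c_N\la\Phi'_0,\Phi_0\ra .
\end{equation}

The right side tends to $c_N$. On the left, the exponentials cancel in the
terms $\la a'_j,Ta_k\ra$. Their sum tends to $4\chi$, by Proposition
\ref{pairing} and dominated convergence. The other terms tend to zero:
\begin{align*}
|\la r'_j,Tr_k\ra|&\le R^2\|r'_j\|_*\|r_k\|_*=O(R^{6-2b}),\\
|\la a'_j,Tr_k\ra|&\le CR^{2+2j-b}\|r_k\|=O(R^{6-2b}),\qquad j=1,2,\\
|\la a'_0,Tr_2\ra|&\le C\|\Psi^m\|_3\|r_2\|_{-1}\le C\|Dr_2\|=O(R^{3-b}).
\end{align*}
The last line uses \eqref{hardy}, which applies because $r_2$ has nonzero
charge. The terms $\la r'_j,Ta_k\ra$ are estimated in the same way. Hence
\eqref{final} becomes $4\chi=c_N$.
\end{proof}

\section{Analysis along the potential valleys}

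We prove Propositions \ref{weighted} and \ref{profile} together, by induction
on $\dim\fg$. We may thus use Proposition \ref{weighted} for every $\fl'$. The
underlying Born--Oppenheimer picture is well known (see
\cite{SS,FGHHY,HH,Qi}, and \cite{Mur} for sharper decay when $N=2$). We give
a proof of the form needed here.

\subsection{Transverse oscillators}

Fix $\fl$, let $L\subset K$ be the corresponding connected subgroup, and let
$\fm=\fl^\perp$. Split $\fm$ into oriented planes $\fm_\alpha$ on which
$\zeta\in\fz$ acts as $(\alpha,\zeta)J_\alpha$. Here $\alpha\in\fz$, and
$J_\alpha$ is the quarter turn. For $z\in\fz^9$ put
$\xi_\alpha=((\alpha,z_I))_I\in\R^9$, and call $z$ \emph{regular} if all
$\xi_\alpha\ne0$. The stabilizer of a regular $z$ is $L$. The orthogonal
complement of $[\fm,z]$ in $\fm^9$ is
$\mathcal N_z=\bigoplus\xi_\alpha^\perp\otimes\fm_\alpha$. The conjugates of
the regular points, for the various $\fl$, partition $\{V=0\}\setminus0$ into
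finitely many strata.

In a narrow conical neighbourhood of the orbit of a regular point $z_0$, each
$X$ is conjugate, uniquely up to $L$, to
$$
x+y,\qquad x=z+w,\quad z\in\fz^9,\quad w\in(\fl')^9,\quad y\in\mathcal N_z,
$$
with $z$ near the ray through $z_0$ and $|w|+|y|\ll|z|$. The
$\fm_\alpha$-component of $[X_I,X_J]$ is
$J_\alpha(\xi_{\alpha I}y_J-\xi_{\alpha J}y_I)+O((|w|+|y|)|y|)$. Hence
\begin{equation}\label{Vlower}
V\ge c|z|^2|y|^2 .
\end{equation}

We represent a state by the $L$-equivariant function $j^{1/2}\psi(x+y)$, where
$j(x,y)$ is the Jacobian. A derivative along $[\zeta,X]$, $\zeta\in\fm$, acts
on invariant states as the fermionic generator $G(\zeta)$. This generator is a
sum of terms $\theta_\fm\theta_\fl$ and $\theta_\fm\theta_\fm$. Decompose each
direction in $\fg^9$ into such a vector and a vector tangent to the space of
$(x,y)$. This gives
$$
D=D_\fl+D_\perp(x)+D' .
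$$
Here $D_\fl$ is formed with the derivative $\nabla_x$ of the projected
connection on the bundle $\mathcal N$. If $\pi_x$ is the projection of $\fm^9$
onto $\mathcal N_z$ along $[\fm,x]$, then
\begin{align*}
D_\perp(x)&=-i\big(\theta_\fm(\gamma^I\eta),(\pi_x^*\partial_y)_I\big)
+\big(\theta_\fm(\gamma^{IJ}\eta),[x_I,y_J]\big),\\
D'&=\tfrac12\big(\theta(\gamma^{IJ}\eta),[y_I,y_J]\big)
+b_1\nabla_x+b_2\partial_y+b_0 .
\end{align*}
The coefficients $b_1,b_2$ are smooth, linear in $\theta$, homogeneous of degree
zero in $(x,y)$, and vanish at $y=0$. The term $b_0$ is smooth and homogeneous
of degree $-1$. At $y=0$ it consists of Jacobian terms linear in $\theta$ and of
terms $\theta_\fm G(\zeta)$.

At $x=z$, a direct calculation shows that $D_\perp^2$ equals
\begin{equation}\label{osc}
\sum_\alpha\big(-\Delta_{y_\alpha}+|\xi_\alpha|^2|y_\alpha|^2\big)+H_F(z)
\end{equation}
plus a multiple of the generator of $(\eta\cdot\gamma^I\eta)z_I\in\fz$. Since
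$\fz$ acts trivially on $x$ and on $\theta_\fl$, our states are
$\fz$-invariant in the variables $(y,\theta_\fm)$, so this last term drops out.

Each plane contributes to \eqref{osc} sixteen oscillators, with total ground
state energy $16|\xi_\alpha|$. It also has a unique fermionic ground state, of
energy $-16|\xi_\alpha|$. Both ground states are neutral under $J_\alpha$. The
stabilizer $\Spin(8)$ of $\xi_\alpha$ acts trivially on their product. We can
therefore choose this product covariantly under $\Spin(9)$ and dilations. The
product over all planes is an $L$-invariant unit vector $\Omega_z$, independent
of $\eta$. It spans the kernel of \eqref{osc}, and the gap has order $|z|$.

On $\fz$-invariant states, $D_\perp(x)-D_\perp(z)$ has relative bound
$O(|w|/|z|)$. The spectrum of $D_\perp(x)$ is symmetric, because the operator
is odd in $\theta_\fm$. So the simple eigenvalue $0$ persists, with a gap of
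order $|z|^{1/2}$. Let $\Omega_x$ be the normalized projection of $\Omega_z$
onto this kernel. It is $L$-equivariant and has definite fermion parity. After
rescaling $y$ by $|z|^{1/2}$, it is a Schwartz function which depends smoothly
on $x/|z|$.

\subsection{Proof of Proposition \ref{profile}}

Work near $Rz_0$. Multiply $\psi_R$ by a cutoff in $x/R$, and by a cutoff in
$y$ which equals $1$ for $|y|\le1$ and $0$ for $|y|\ge2$. Call the result
$\psi'$, and put
$$
u(x)=\la\Omega_x,\psi'(x,\cdot)\ra\in\cF_\fl .
$$
Let $P'$ be the projection onto $\cK_{\fl'}$ in the variable $w$. Near $z_0$,
the profile is the weak limit of $R^{9\dim\fz/2}(P'u)(Rz)$, up to a phase and a
constant fixed below. Only $|w|=o(R)$ contributes to this limit, and there
$\Omega_x-\Omega_z\to0$. So the local definitions are independent of the cutoffs
and fit together on the regular set, and (a) follows.

Assume now that $RD\psi_R$ is bounded. By \eqref{basic}, any limit $\nu_0$ of
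the rescaled measures $|\psi_R|^2dX$ is carried by $\{V=0\}$. By \eqref{basic}
and \eqref{Vlower} we have, locally,
$$
\|\nabla\psi_R\|+R\||y|\psi_R\|=O(R^{1/2}).
$$
Hence the cutoff in $y$ removes no mass in the limit, and $D\psi'$ and
$D'\psi'$ are bounded. The anticommutator $\{D_\fl,D_\perp\}$ has the form
$O(1)y+O(R^{-1})\partial_y$, so its expectation is bounded too. Expanding
$\|(D_\fl+D_\perp)\psi'\|^2$ shows that $D_\perp\psi'$ is bounded. By the gap,
\begin{equation}\label{BO}
\psi'=\Omega_xu+O(R^{-1/2}).
\end{equation}

Pair $D\psi'$ with $\Omega_x$, and move the $y$-derivatives onto $\Omega_x$.
The operator $D_\perp$ drops out. Acting on $\Omega_x$, the operators $y$,
$\partial_y$ and $\nabla_x$ have sizes $R^{-1/2}$, $R^{1/2}$ and $R^{-1}$. With
\eqref{BO} we get
\begin{equation}\label{effective}
\la\Omega_x,D\psi'\ra=(D_\fl+\Lambda(x))u
+R^{-3/2}\la\Omega'_x,\nabla_x\psi'\ra+O(R^{-3/2}).
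\end{equation}
Here $\Omega'_x$ and $R\nabla_x\Omega'_x$ are bounded. The matrix $\Lambda(x)$ is
smooth and homogeneous of degree $-1$. It is the expectation in $\Omega_x$ of
four terms: the $[y,y]$-term, the part of $b_2\partial_y$ linear in $y$, the
term $b_0(x,0)$, and the derivative in $D_\fl$ acting on $\Omega_x$.

The left side of \eqref{effective} is $O(R^{-1})$, since $\Omega_x$ is
negligible for $|y|\ge1$. Therefore
$$
\|\nabla_zu\|^2+\|D_{\fl'}u\|^2=\|D_\fl u\|^2=O(R^{-2}).
$$
By Rellich's theorem, the rescaled $P'u$ converges strongly. By \eqref{hardy}
for $\fl'$, the norm of $(1-P')u$ on $|w|<\delta R$ is $O(\delta)$. Letting
$\delta\to0$, we see that $\nu_0$ is given on this stratum by the squared
modulus of the profile. Each orbit in the stratum meets $\fz^9$ in the same
finite number of points, and we absorb this number in the normalization.
Summing over the strata proves the mass formula in (b).

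Next test \eqref{effective} against $g(z/R)k(w)$, with $g\in C_0^\infty$ and
$k\in\cK_{\fl'}$. We have $\nabla k\in L^2$. After an integration by parts, the
term containing $\nabla_x\psi'$ is thus $O(R^{-3/2})$. So the profile of
$RD\psi_R$ is $(D_\fz+\Lambda(z))u_\fl$ on the regular set.

We claim that $\Lambda(z)$ is a pure gauge. By the parity of $\Omega_z$ it is
linear in $\theta_\fl$, and by $L$-invariance it involves only $\theta_\fz$.
The term $b_2$ does not contribute. Indeed, at $w=0$ a direction in $\fz^9$
differs from its horizontal lift by a vector $[\zeta,z]$ with $\zeta=O(|y|)$,
and this is $[\zeta,X]+O(|y|^2)$. The other three contributions are sums over
the planes; for the Jacobian this holds because $j(z,0)$ is a multiple of
$\prod|\xi_\alpha|^2$. Consequently
$$
\Lambda(z)=\sum_\alpha\big(\theta(a(\xi_\alpha)\eta),\alpha\big),
$$
where the $16\times16$ matrix $a(\xi)$ is the same function for every plane. It
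is $\Spin(9)$-equivariant and homogeneous of degree $-1$. By Schur's lemma for
$\Spin(8)$, it is a combination of $1/|\xi|$ and $\xi_I\gamma^I/|\xi|^2$.
Reversing the orientation of a plane changes the signs of $\alpha$ and
$\xi_\alpha$, but not the contribution of that plane. So $a$ is odd, and
$a(\xi)=a_0\xi_I\gamma^I/|\xi|^2$. The constant $a_0$ is real, because the
compression of $D$ to the states $\Omega_xg(x/R)$ is symmetric. Thus
$$
D_\fz+\Lambda=e^{-i\Theta}D_\fz e^{i\Theta},\qquad
\Theta=a_0\sum_\alpha\log|\xi_\alpha| .
$$
We include the factor $e^{i\Theta}$ in the definition of all profiles.

Finally, the nonregular points form subspaces of codimension nine. A cutoff at
distance $\delta$ from them has gradient of local $L^2$ norm $O(\delta^{7/2})$.
Since the profiles are in $L^2$, the first-order equation extends across these
subspaces. \qed

\subsection{Proof of Proposition \ref{weighted}}

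We use a three-annulus argument (cp.\ \cite{Simon}). Let
$\mathcal A_j=\{e^j\le|X|<e^{j+1}\}$ and
$$
x_j=e^{-j}\|\psi\|^2_{L^2(\mathcal A_j)},\qquad
d_j=e^j\|D\psi\|^2_{L^2(\mathcal A_{j-1}\cup\mathcal A_j\cup\mathcal A_{j+1})} .
$$
We claim that for $0<t<8$ there is a $C$ such that, for all $\psi$ and all
$j\ge C$,
\begin{equation}\label{three}
2\cosh(t)\,x_j\le x_{j-1}+x_{j+1}+Cd_j .
\end{equation}

A solution of the free Dirac equation on an annulus in $\R^d$ is a sum of
homogeneous solutions which are orthogonal on spheres. Their degrees are
$k\ge0$ or $k\le1-d$. For each of them $x_j$ is proportional to
$e^{(2k+d-1)j}$, and $|2k+d-1|\ge8$ when $d\ge9$. Free solutions therefore
satisfy \eqref{three} with $t=8$ and $d_j=0$.

If the claim failed, there would be counterexamples with $j\to\infty$ and
$C\to\infty$. Normalize them on $\mathcal A_j$ and put $R=e^j$. They are bounded
on the three annuli, and $RD\psi\to0$ there. By Proposition \ref{profile},
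their profiles are free solutions. The profiles carry all of the limiting mass
on the middle annulus, and at most the limiting mass on the other two. This
contradicts the inequality with $t=8$, so \eqref{three} holds.

We may assume $a'\le a$. Choose $t<8$ larger than
$t'=\max(|2a+1|,|2a'+1|)$. The weights
$$
w_j=\min\big(e^{(2a+1)j},Me^{(2a'+1)j}\big)
$$
satisfy $\sum w_jx_j<\infty$ and $w_{j-1}+w_{j+1}\le2\cosh(t')\,w_j$. Multiply
\eqref{three} by $w_j$, sum over $j\ge C$, and let $M\to\infty$. This gives
\eqref{west}.

By \eqref{west}, the kernel of $D$ in $\cH_a$ is independent of
$a\in(-\frac92,\frac72)$. By \eqref{west}, local ellipticity and Rellich's
theorem, it is finite-dimensional and $D:\cE_a\to\cH_{a+1}$ has closed range.
The annihilator of the range is the kernel of $D$ in $\cH_{-a-1}$. This is again
$\cK$, since $-a-1$ lies in the same interval. Finally, \eqref{hardy} is the
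open mapping theorem for $a=-1$. \qed

\begin{thebibliography}{99}\small

\bibitem{dWHN} B. de Wit, J. Hoppe, H. Nicolai, \emph{On the quantum mechanics of supermembranes}, Nucl. Phys. B 305 (1988) 545.

\bibitem{BFSS} T. Banks, W. Fischler, S. Shenker, L. Susskind, \emph{M theory as a matrix model: a conjecture}, hep-th/9610043.

\bibitem{dWLN} B. de Wit, M. L\"uscher, H. Nicolai, \emph{The supermembrane is unstable}, Nucl. Phys. B 320 (1989) 135.

\bibitem{Lundholm} D. Lundholm, \emph{Weighted supermembrane toy model}, arXiv:0904.4517.

\bibitem{Yi} P. Yi, \emph{Witten index and threshold bound states of D-branes}, hep-th/9704098.

\bibitem{SS} S. Sethi, M. Stern, \emph{D-brane bound states redux}, hep-th/9705046.

\bibitem{MNS} G. Moore, N. Nekrasov, S. Shatashvili, \emph{D-particle bound states and generalized instantons}, hep-th/9803265.

\bibitem{PR} M. Porrati, A. Rozenberg, \emph{Bound states at threshold in supersymmetric quantum mechanics}, hep-th/9708119.

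\bibitem{KS} V. Kac, A. Smilga, \emph{Normalized vacuum states in $\mathcal N=4$ supersymmetric Yang--Mills quantum mechanics with any gauge group}, hep-th/9908096.

\bibitem{OAI} OpenAI, \emph{The unique threshold bound state of the $SU(N)$ BFSS model}, preprint, September 2026, github.com/openai/math.

\bibitem{KT} D. Kabat, W. Taylor, \emph{Linearized supergravity from Matrix theory}, hep-th/9712185.

\bibitem{HM} A. Herderschee, J. Maldacena, \emph{Three point amplitudes in matrix theory}, J. Phys. A 57 (2024) 165401.

\bibitem{GGV} M. Green, M. Gutperle, P. Vanhove, \emph{One loop in eleven dimensions}, hep-th/9706175.

\bibitem{KK} E. Keski-Vakkuri, P. Kraus, \emph{Short distance contributions to graviton-graviton scattering: Matrix theory versus supergravity}, hep-th/9712013.

\bibitem{HPSW} R. Helling, J. Plefka, M. Serone, A. Waldron, \emph{Three graviton scattering in M-theory}, hep-th/9905183.

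\bibitem{HHIN} M. Hanada, Y. Hyakutake, G. Ishiki, J. Nishimura, \emph{Holographic description of a quantum black hole on a computer}, Science 344 (2014) 882.

\bibitem{Mur} T. Muramatsu, \emph{Threshold response and absolute normalization of the two-D0-brane bound state in Matrix theory}, arXiv:2612.14822.

\bibitem{BL} K. Bajaj, H. W. Lin, \emph{Solving the $SU(2)$ BFSS model}, arXiv:2611.14512.

\bibitem{MSY} A. Michel, J. Scheinpflug, X. Yin, \emph{99.9\ldots\% of the $SU(2)$ BFSS ground state}, arXiv:2611.09837.

\bibitem{MVZ} J. Matos, J. Vilas Boas, X. Zhao, \emph{Bootstrapping matrix quantum mechanics with localisation: from BMN to BFSS}, arXiv:2612.29514.

\bibitem{SS2} S. Sethi, M. Stern, \emph{Invariance theorems for supersymmetric Yang--Mills theories}, hep-th/0001189.

\bibitem{HH2} D. Hasler, J. Hoppe, \emph{Zero energy states of reduced super Yang--Mills theories in $d+1=4$, $6$ and $10$ dimensions are necessarily $\Spin(d)$ invariant}, hep-th/0211226.

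\bibitem{Pol} J. Polchinski, \emph{M-theory and the light cone}, hep-th/9903165.

\bibitem{Lin} H. W. Lin, \emph{Bootstrap bounds on D0-brane quantum mechanics}, arXiv:2302.04416.

\bibitem{CPY} S. Chester, S. Pufu, X. Yin, \emph{The M-theory S-matrix from ABJM: beyond 11D supergravity}, arXiv:1804.00949.

\bibitem{Witten} E. Witten, \emph{Supersymmetry and Morse theory}, J. Diff. Geom. 17 (1982) 661.

\bibitem{HLT} J. Hoppe, D. Lundholm, M. Trzetrzelewski, \emph{Octonionic twists for supermembrane matrix models}, arXiv:0803.1316.

\bibitem{KN} G. Kempf, L. Ness, \emph{The length of vectors in representation spaces}, Lecture Notes in Math. 732 (1979) 233.

\bibitem{Was} A. Wasserman, \emph{Equivariant differential topology}, Topology 8 (1969) 127.

\bibitem{FGHHY} J. Fr\"ohlich, G. M. Graf, D. Hasler, J. Hoppe, S.-T. Yau, \emph{Asymptotic form of zero energy wave functions in supersymmetric matrix models}, hep-th/9904182.

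\bibitem{HH} D. Hasler, J. Hoppe, \emph{Asymptotic factorization of the ground state for $SU(N)$ invariant supersymmetric matrix models}, hep-th/0206043.

\bibitem{Qi} M. Qi, \emph{The matrix in pieces: complete BFSS scattering at finite rank}, arXiv:2611.31649.

\bibitem{Simon} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Lecture Notes in Math. 1161 (1985) 206.

\end{thebibliography}

\end{document}
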